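\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fn}{Fn}

\begin{document}

\title[An injective $C(K)$ space]{An injective $C(K)$ space which is not isomorphic to any $1$-injective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a compact, Hausdorff space $K$ such that $C(K)$ is $2$-injective and is not isomorphic to any $1$-injective Banach space. This answers the isomorphism problem for injective Banach spaces in the negative. The constant $2$ is the least possible for a real $C(K)$ space. The proof computes a multiplicity index of the spaces $C_F(L)^j\oplus C(L)^k$, where $L$ is a suitable extremally disconnected space and $F$ is a retract of $L$.
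\end{abstract}
\maketitle

\section{Definitions}

When $K$ is countably infinite and compact, the Szlenk index of $C(K)$ determines its isomorphism class \cite{BessagaPelczynski, Samuel}. Causey \cite{Causey} computed this index for every compact, Hausdorff $K$. Outside the countable case it leaves much undecided. It does not detect multiplicity, as is shown by Semadeni's non-isomorphic spaces $C([0,\omega_1])$ and $C([0,\omega_1 2])$ \cite{Semadeni}, and it equals $\infty$ whenever $K$ is not scattered. Here we introduce an index which counts multiplicities for certain non-scattered $K$, and use it to settle an old question about injective spaces.

A Banach space $X$ is \emph{$\lambda$-injective} if, whenever $E$ is a subspace of a Banach space $G$, each operator $T:E\to X$ has an extension to $G$ of norm at most $\lambda\|T\|$. It is \emph{injective} if it is $\lambda$-injective for some $\lambda$ or, equivalently, if it is complemented in every Banach space containing it. A compact, Hausdorff space is \emph{Stonean} if it is extremally disconnected, that is, if its open sets have open closures. By the theorem of Nachbin, Goodner, and Kelley \cite{Nachbin, Goodner, Kelley}, extended to complex scalars by Hasumi \cite{Hasumi}, a Banach space is $1$-injective if and only if it is isometric to $C(\Omega)$ for a Stonean $\Omega$. The \emph{isomorphism problem} left by this theorem asks whether every injective space is isomorphic to a $1$-injective space. See \cite{Zippin} and \cite[Chapter 6]{ACCGM} for its history.

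\begin{theorem}\label{main theorem}
There is a compact, Hausdorff space $K$ such that $C(K)$ is $2$-injective and is not isomorphic to any $1$-injective Banach space.
\end{theorem}

This holds for real and for complex scalars. The complex case is deduced from the real one at the end of the paper, and until then all spaces are real. Operators are bounded and linear, and finite direct sums carry the maximum norm. For a closed subset $F$ of a compact space $L$, we write $C_F(L)=\{f\in C(L): f|_F=0\}$. The space $K$ consists of two copies of the following space $L$, glued together along $F$.

\begin{theorem}\label{classification}
There are a Stonean space $L$ and a retract $F$ of $L$ such that the spaces
$$Y_{j,k}=C_F(L)^j\oplus C(L)^k,\qquad j,k=0,1,2,\ldots,$$
have the following properties.
\begin{enumerate}[(i)]
\item $Y_{j,k}$ is $2$-injective, and it is isomorphic to a $1$-injective space if and only if $j=0$.
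\item $Y_{j,k}$ is isomorphic to a subspace of $Y_{j',k'}$ if and only if $k\leqslant k'$ and $j+k\leqslant j'+k'$.
\end{enumerate}
\end{theorem}

In particular, the $1$-injective space $C(L)$ contains no isomorphic copy of its square.

The isomorphism problem is known to have a positive answer for injective subspaces of $\ell_\infty$, by Lindenstrauss \cite{Lindenstrauss}, and for injective biduals, by Haydon \cite{Haydon}. Amir \cite{Amir} and Isbell and Semadeni \cite{IsbellSemadeni} proved that $K$ is Stonean whenever $C(K)$ is $\lambda$-injective for some $\lambda<2$, so the constant in Theorem \ref{main theorem} cannot be lowered. Producing injective $C(K)$ spaces by making identifications in a Stonean space goes back to these papers and to Wolfe \cite{Wolfe}. What is new here is that such an identification can take $C(K)$ outside every $1$-injective isomorphism class. Plebanek and Salguero-Alarc\'on \cite{PS} solved the related problem of finding a complemented subspace of a $C(K)$ space which is not isomorphic to a $C(K)$ space. Their example is Asplund, and so is not injective.

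The construction borrows two ideas from set theory and topology. One is to make a Boolean algebra rigid by attaching a different invariant, here a stationary set, to each member of a dense subset. This comes from the work of McAloon \cite{McAloon} and Shelah \cite{Shelah}. We need a version which controls linear operators, in the spirit of Koszmider's spaces with few operators \cite{Koszmider}. The other is the maximality argument behind the irresolvable spaces of Hewitt \cite{Hewitt} and van Douwen \cite{vanDouwen}.

\section{Preliminaries}

We identify each element $b$ of a Boolean algebra $\bB$ with a clopen subset of the Stone space of $\bB$, and write $C(\bB)$ for the continuous functions on that space. The indicator of $b$ is $1_b$, and $M_b$ is multiplication by $1_b$. The indicators span a dense subspace of $C(\bB)$. A homomorphism $g:\bB\to\bB'$ induces a positive contraction $C(\bB)\to C(\bB')$ taking $1_b$ to $1_{g(b)}$. The Stone space of $\bB$ is Stonean exactly when $\bB$ is complete. A subset of $\bB$ is \emph{dense} if it has a non-zero member below each non-zero element of $\bB$.

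The following standard facts will be needed.

\begin{proposition}\label{facts}
\begin{enumerate}[(i)]
\item A homomorphism from a subalgebra of $\bB$ into a complete Boolean algebra extends to a homomorphism on $\bB$.
\item Every Boolean algebra $\bD$ is a dense subalgebra of a complete algebra $\overline{\bD}$, its completion. Each element of $\overline{\bD}$ is the supremum of a disjoint subfamily of $\bD$.
\item Suppose that a partially ordered set $P$ is separative, meaning that whenever $p\not\leqslant q$, some $p'\leqslant p$ has no common lower bound with $q$. Then $P$ is order isomorphic to a dense set of non-zero elements of a complete Boolean algebra.
\item If $\kappa>\aleph_1$ is regular, the set of ordinals below $\kappa$ of cofinality $\omega_1$ contains $\kappa$ pairwise disjoint sets which are stationary, that is, which meet every closed, unbounded subset of $\kappa$.
\item Any family of more than $2^{\aleph_1}$ functions, each $\{0,1\}$-valued with domain of cardinality at most $\aleph_1$, has two members whose union is a function.
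\item If $\Omega$ is Stonean, the operators from $C(\bB)$ to $C(\Omega)$ form a Dedekind complete vector lattice, in which
$$|T|f=\sup\{|Tg|: |g|\leqslant f\}\qquad (f\geqslant 0).$$
In particular, $\|TM_b\|=\bigl\||T|1_b\bigr\|$. Every increasing, norm bounded sequence of positive operators has a supremum in this lattice.
\end{enumerate}
\end{proposition}

Item $(i)$ is Sikorski's extension theorem. For $(i)$ and $(ii)$ see \cite{Koppelberg}, for $(iii)$ and $(iv)$ see \cite[Chapters 14 and 8]{Jech}, and for $(v)$ see \cite[Lemma VII.6.10]{Kunen}. Since norm bounded subsets of $C(\Omega)$ are order bounded, $(vi)$ follows from the Riesz--Kantorovich theorem \cite[Chapter 1]{AB}.

\begin{lemma}\label{retraction}
Let $\bD$ be a subalgebra of a complete Boolean algebra $\bB$. There is an idempotent homomorphism $\bB\to\bB$ whose range contains $\bD$ as a dense subalgebra.
\end{lemma}

\begin{proof}
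Extend the inclusion of $\bD$ to a homomorphism $\overline{\bD}\to\bB$. This extension is one-to-one because $\bD$ is dense in $\overline{\bD}$. Its range $\bD'$ is therefore a complete Boolean algebra in its own right, in which $\bD$ is dense. Now extend the identity of $\bD'$ to a homomorphism $\bB\to\bD'$.
\end{proof}

The periodic subsets of $\nn$ form an atomless subalgebra of the power set $2^\nn$ which separates the points of $\nn$. The union of a chain of atomless subalgebras is atomless, so we may fix a maximal atomless subalgebra $\bE$ of $2^\nn$ containing the periodic sets. An algebra with a dense, atomless subalgebra is atomless. Hence Lemma \ref{retraction} and maximality give a homomorphism $r:2^\nn\to\bE$ which is the identity on $\bE$. For $z\in\nn$, define the ultrafilter
$$\cU_z=\{A\subset\nn: z\in r(A)\}.$$
A set $A\in\bE$ belongs to $\cU_z$ if and only if $z\in A$. In particular, the ultrafilters $\cU_z$ are distinct.

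\begin{lemma}\label{irresolvable}
For every partition of $\nn$ into finitely many sets, one of the sets contains a non-empty member of $\bE$.
\end{lemma}

\begin{proof}
It is enough to show that, given $\varnothing\neq A\in\bE$ and $D\subset\nn$, some non-empty member of $\bE$ lies in $A\cap D$ or in $A\setminus D$. If not, every non-empty $B\in\bE$ with $B\subset A$ meets both $D$ and its complement. Then $A\cap D\notin\bE$. Let $\bE'$ be the algebra generated by $\bE$ and $A\cap D$. Each non-empty member of $\bE'$ contains either a non-empty $B\in\bE$, or a set $B\cap D$ or $B\setminus D$ with $\varnothing\neq B\in\bE$ and $B\subset A$. In each case, splitting $B$ into two non-empty members of $\bE$ splits this set into two non-empty members of $\bE'$. Thus $\bE'$ is atomless, contrary to maximality.
\end{proof}

We next construct $L$. Put
$$\nu=2^{\aleph_1},\qquad \theta=2^\nu,\qquad \kappa=\theta^+.$$
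Then $\kappa$ is regular, $\theta^\nu=\theta$, and $\kappa^{\aleph_1}=\kappa$. Let $\Fn$ be the set of $\{0,1\}$-valued functions whose domains are subsets of $\kappa$ of cardinality at most $\aleph_1$. A \emph{label} is a family $t=(t_a)_{a\in A}$, where $A\subset\nn$ and each $t_a\in\Fn$. There are $\kappa$ labels. By Proposition \ref{facts}$(iv)$, we may assign to the labels $t$ pairwise disjoint stationary sets $\Gamma_t\subset\kappa$ consisting of ordinals of cofinality $\omega_1$. After deleting a bounded part of each $\Gamma_t$, we have
\begin{equation}\label{below}
\dom t_a\subset\delta\qquad\text{for all } t=(t_a)_{a\in A},\ a\in A,\ \delta\in\Gamma_t.
\end{equation}
Say that $p\in\Fn$ \emph{accumulates} at $\delta$ if $\delta\cap\dom p$ is unbounded in $\delta$. For $a\in\nn$, let $P_a$ be the set of $p\in\Fn$ obeying the following rule for every label $t=(t_i)_{i\in A}$:
\begin{equation}\label{rule}
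\text{if $p$ accumulates at some $\delta\in\Gamma_t$, then $a\in A$ and $t_a\subset p$.}
\end{equation}

\begin{lemma}\label{conditions}
Fix $a\in\nn$.
\begin{enumerate}[(i)]
\item Every countable member of $\Fn$ belongs to $P_a$.
\item If a countable union of members of $P_a$ is a function, it belongs to $P_a$.
\item If $p\in P_a$ and $\rho<\kappa$, then $p|_\rho\in P_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ have cofinality $\omega_1$. No countable function accumulates at $\delta$, and a countable union accumulates at $\delta$ only if one of its terms does. This gives $(i)$ and $(ii)$. If $p|_\rho$ accumulates at $\delta\in\Gamma_t$, then so does $p$, and $\delta\leqslant\rho$. Hence $(iii)$ follows from \eqref{below} and \eqref{rule}.
\end{proof}

Order $P_a$ by reverse inclusion. A member of $P_a$ can be extended within $P_a$ by giving it either value at any one new point, so $P_a$ is separative. Regard $P_a$ as a dense subset of a complete Boolean algebra $\bB_a$. For $p,q\in P_a$, the meet $p\wedge q$ is $p\cup q$ if this is a function, and is $0$ otherwise. The empty function is the unit, and the two functions with domain $\{\alpha\}$ are complements of one another. Set
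$$\bA=\prod_{a\in\nn}\bB_a,\qquad \cP=\prod_{a\in\nn}P_a\subset\bA.$$
Thus for $V,W\in\cP$, the inequality $W\leqslant V$ means that $W_a\supset V_a$ for all $a$. For $\rho<\kappa$, let $\cP_\rho$ consist of those $V\in\cP$ with $\dom V_a\subset\rho$ for all $a$. Then $|\cP_\rho|\leqslant\theta^{\aleph_1}=\theta$, and $\cP=\bigcup_{\rho<\kappa}\cP_\rho$. For countable $\sigma\in\Fn$, let $[\sigma]\in\cP$ be the constant sequence with value $\sigma$. For $A\subset\nn$, let $e_A\in\bA$ be $1$ on $A$ and $0$ elsewhere. For $b\in\bA$, let $\supp b=\{a: b_a\neq0\}$.

Given $z\in\nn$, let $\bL_z$ be the completion of the ultraproduct $\prod_a\bB_a/\cU_z$, and let $h_z:\bA\to\bL_z$ be the natural homomorphism. Its range is dense, and
$$h_z(b)\neq0\quad\Longleftrightarrow\quad\supp b\in\cU_z.$$
Let $L_z$ be the Stone space of $\bL_z$, and let $L$ be the Stone space of the complete algebra $\bL=\prod_z\bL_z$. The spaces $L_z$ are disjoint, clopen subsets of $L$, and
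$$C(L)=\Bigl(\bigoplus_{z\in\nn} C(L_z)\Bigr)_{\ell_\infty}.$$
Let $h=(h_z)_z:\bA\to\bL$. We denote the operators induced by $h_z$ and $h$ by $H_z:C(\bA)\to C(L_z)$ and $H:C(\bA)\to C(L)$. Observe that for $A\in\bE$ and $b\in\bA$,
\begin{equation}\label{cut}
h_z(b\wedge e_A)=h_z(b)\ \text{ if } z\in A,\qquad h_z(b\wedge e_A)=0\ \text{ if } z\notin A.
\end{equation}

\begin{lemma}\label{poset}
Fix $z\in\nn$.
\begin{enumerate}[(i)]
\item Every decreasing sequence in $\cP$ has a lower bound in $\cP$.
\item If $V\in\cP$, then $h_z(V)\neq0$. For each non-empty, open $O\subset h_z(V)$, there is $W\in\cP$ with $W\leqslant V$ and $h_z(W)\subset O$.
\item Every disjoint family in $\bL_z$ has cardinality at most $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Take unions in each coordinate and use Lemma \ref{conditions}$(ii)$.

$(ii)$ The first statement holds because $\supp V=\nn$. Choose $b\in\bA$ with $0\neq h_z(b)\subset O$. Then $A=\supp(V\wedge b)\in\cU_z$. Take $W_a\in P_a$ below $V_a\wedge b_a$ for $a\in A$, and $W_a=V_a$ for $a\notin A$.

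$(iii)$ Each non-zero member of the family contains some $h_z(V)$, $V\in\cP$. View these $V$ as partial functions on $\nn\times\kappa$. If there were more than $\nu$ of them, Proposition \ref{facts}$(v)$ would give two whose meet lies in $\cP$. Their images under $h_z$ would not be disjoint.
\end{proof}

\begin{lemma}\label{F}
There is a retract $F$ of $L$ which is disjoint from every $L_z$ and meets every non-empty set $h(b)$, $b\in\bA$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{retraction} to $h(\bA)\subset\bL$ to obtain an idempotent homomorphism $\pi$. By Stone duality, $\pi$ is the operation of taking preimages under a continuous retraction of $L$ onto a closed subset $F$. A clopen set $d$ meets $F$ if and only if $\pi(d)\neq0$. Since $\pi h=h$, the set $F$ meets each non-empty $h(b)$.

Suppose $\pi(L_z)\neq0$. By density, there is $b\in\bA$ with $0\neq h(b)\leqslant\pi(L_z)$. The set $\{y\in\nn: h_y(b)\neq0\}=r(\supp b)$ is a non-empty member of $\bE$. As $\bE$ is atomless, it contains a non-empty $A\in\bE$ with $z\notin A$. By \eqref{cut}, $d=h(b\wedge e_A)$ is non-zero and disjoint from $L_z$. Hence $d=\pi(d)$ is disjoint from $\pi(L_z)$, whereas $d\leqslant h(b)\leqslant\pi(L_z)$. This is a contradiction.
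\end{proof}

The spaces $L$ and $F$ are now fixed. For a Banach space $Y$, define the \emph{multiplicity index} $m(Y)\in\{0,1,\ldots,\infty\}$ to be the supremum of those $n$ for which there are operators $T_1,\ldots,T_n:C(\bA)\to Y$ satisfying
\begin{equation}\label{index}
\Bigl\|\sum_{i=1}^n s_iT_iM_b\Bigr\|\geqslant\max_i|s_i|
\end{equation}
for all scalars $s_i$ and all $b\in\bA$ with $h(b)\neq0$. If $Y$ is isomorphic to a subspace of $Y'$, then $m(Y)\leqslant m(Y')$, as one sees by composing with a multiple of the embedding. In particular, $m$ is an isomorphic invariant. We will show that $m(Y_{j,k})=k$, and that this index would be at least $j+k$ if $Y_{j,k}$ were isomorphic to a $1$-injective space.

\section{The upper estimates}

The upper estimates rest on the following theorem. It says that, below a suitable member of $\cP$, every operator from $C(\bA)$ to $C(L_z)$ is a multiple of $H_z$.

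\begin{theorem}\label{rigidity}
Let $z\in\nn$, let $T:C(\bA)\to C(L_z)$ be an operator, and let $V_0\in\cP$. There are $W\in\cP$ with $W\leqslant V_0$ and a scalar $c$ such that
$$TM_W=cH_zM_W.$$
\end{theorem}

We first prove two lemmas on positive operators. The first is a counting argument. The second is where the stationary sets are used.

\begin{lemma}\label{block}
Let $S:C(\bA)\to C(L_z)$ be positive and let $\rho<\kappa$. There is a non-empty, countable $\sigma\in\Fn$ with $\rho\cap\dom\sigma=\varnothing$ such that $S1_{[\sigma]}$ has a zero in $h_z(Q)$ for every $Q\in\cP_\rho$.
\end{lemma}

\begin{proof}
Let $\bD$ be the subalgebra of $\bL_z$ generated by $h_z(\cP_\rho)$, so that $|\bD|\leqslant\theta$. By Proposition \ref{facts}$(ii)$ and Lemma \ref{poset}$(iii)$, $|\overline{\bD}|\leqslant\theta^\nu=\theta$. It follows that $C(\overline{\bD})$ has cardinality at most $\theta^{\aleph_0}=\theta<\kappa$. Extend the inclusion $\bD\to\overline{\bD}$ to a homomorphism on $\bL_z$, and let $R:C(L_z)\to C(\overline{\bD})$ be the induced operator. For countable $\tau\in\Fn$, write $u(\tau)=RS1_{[\tau]}\geqslant0$.

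We choose finite functions $\varnothing=\sigma_0\subset\sigma_1\subset\cdots$ recursively. Given $\sigma_n$, the cardinality bound provides distinct $\alpha,\beta\in\kappa\setminus(\rho\cup\dom\sigma_n)$ such that
$$u(\sigma_n\cup\{(\alpha,1)\})=u(\sigma_n\cup\{(\beta,1)\}).$$
Subtracting $u(\sigma_n\cup\{(\alpha,1),(\beta,1)\})$ from both sides gives
$$u(\sigma_n\cup\{(\alpha,1),(\beta,0)\})=u(\sigma_n\cup\{(\alpha,0),(\beta,1)\}).$$
By positivity, the sum of these two equal functions is at most $u(\sigma_n)$. Thus $\sigma_{n+1}=\sigma_n\cup\{(\alpha,1),(\beta,0)\}$ satisfies $u(\sigma_{n+1})\leqslant u(\sigma_n)/2$. For $\sigma=\bigcup_n\sigma_n$, we obtain $u(\sigma)=0$.

If $Q\in\cP_\rho$ and $S1_{[\sigma]}$ had no zero in the compact set $h_z(Q)$, then $S1_{[\sigma]}\geqslant\ee1_{h_z(Q)}$ for some $\ee>0$. Applying $R$ would give $u(\sigma)\neq0$, since $h_z(Q)$ is a non-zero element of $\bD$.
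\end{proof}

\begin{lemma}\label{local}
Let $S:C(\bA)\to C(L_z)$ be positive, let $V\in\cP$, and let $A\subset\nn$. There is $W\in\cP$ with $W\leqslant V$ such that $S1_{W\wedge e_A}$ vanishes outside $h_z(V\wedge e_A)$.
\end{lemma}

\begin{proof}
For each $\rho<\kappa$, let $\sigma_\rho$ be given by Lemma \ref{block}. For each $Q\in\cP_\rho$ and integer $n\geqslant1$, Lemma \ref{poset}$(ii)$ gives $Q^{\rho,n}\in\cP$ such that
\begin{equation}\label{small}
Q^{\rho,n}\leqslant Q\qquad\text{and}\qquad S1_{[\sigma_\rho]}<1/n\ \text{ on } h_z(Q^{\rho,n}).
\end{equation}
Since $|\cP_\rho|<\kappa$ and $\kappa$ is regular, there is $\varphi(\rho)<\kappa$ such that $[\sigma_\rho]$ and all the $Q^{\rho,n}$ belong to $\cP_{\varphi(\rho)}$. The limit ordinals $\delta<\kappa$ such that $\varphi(\rho)<\delta$ for all $\rho<\delta$ form a closed, unbounded set. Fix $\gamma<\kappa$ with $V\in\cP_\gamma$, consider the label $t=(V_a)_{a\in A}$, and choose such an ordinal $\delta>\gamma$ in $\Gamma_t$.

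Choose an increasing sequence $(\rho_\xi)_{\xi<\omega_1}$ of ordinals below $\delta$, cofinal in $\delta$, such that $\rho_0\geqslant\gamma$ and $\rho_\xi\geqslant\varphi(\rho_\zeta)$ whenever $\zeta<\xi$. The domain of $\sigma_{\rho_\xi}$ lies in $[\rho_\xi,\varphi(\rho_\xi))$. These intervals are disjoint, so
$$\eta=\bigcup_{\xi<\omega_1}\sigma_{\rho_\xi}$$
belongs to $\Fn$ and has domain contained in $[\gamma,\delta)$. This domain has countable intersection with every ordinal below $\delta$. Hence $\delta$ is the only ordinal of cofinality $\omega_1$ at which $\eta$ accumulates. Put
$$W_a=V_a\cup\eta\quad(a\in A),\qquad W_a=V_a\quad(a\notin A).$$
For $a\in A$, the function $W_a$ satisfies \eqref{rule} at $\delta$ by the choice of $t$. It satisfies \eqref{rule} at all other ordinals because $V_a$ does. So $W\in\cP$ and $W\leqslant V$. Moreover,
\begin{equation}\label{ladder}
W\wedge e_A\leqslant[\sigma_{\rho_\xi}]\qquad\text{for every }\xi<\omega_1.
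\end{equation}

Suppose the conclusion fails for this $W$. By Lemma \ref{poset}$(ii)$, applied to the unit of $\bA$, there are $Q\in\cP$ and $n\geqslant1$ such that $h_z(Q)$ is disjoint from $h_z(V\wedge e_A)$ and $S1_{W\wedge e_A}>1/n$ on $h_z(Q)$. The set $B=\supp(Q\wedge V\wedge e_A)$ is not in $\cU_z$. We may therefore replace $Q_a$ by the empty function for $a\in B$ without changing $h_z(Q)$. For $a\notin B$, either $a\notin A$, or $Q_a\cup V_a$ is not a function. It now follows from \eqref{rule} that no $Q_a$ accumulates at $\delta$.

There are only countably many $a$, and $\delta$ has cofinality $\omega_1$. So for some $\xi<\omega_1$, the ordinal $\rho=\rho_\xi$ satisfies
$$\delta\cap\dom Q_a\subset\rho\qquad\text{for all } a\in\nn.$$
By Lemma \ref{conditions}$(iii)$, $\widetilde{Q}=(Q_a|_\rho)_a$ belongs to $\cP_\rho$. Let $Q'=\widetilde{Q}^{\rho,n}$. Each $Q'_a$ extends $Q_a|_\rho=Q_a|_\delta$ and has domain contained in $\varphi(\rho)<\delta$. Thus each $Q_a\cup Q'_a$ is a function, and $Q\wedge Q'\in\cP$. On the non-empty set $h_z(Q\wedge Q')$, \eqref{ladder} and \eqref{small} give
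$$1/n<S1_{W\wedge e_A}\leqslant S1_{[\sigma_\rho]}<1/n,$$
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
In this proof the letters $V$ and $W$, with or without indices, denote members of $\cP$. Let $S=|T|$, and let $\mu(V)$ be the maximum of $S1_V$ on $h_z(V)$. Then $\mu(W)\leqslant\mu(V)$ whenever $W\leqslant V$. Starting from $V_0$, choose $V_{n+1}\leqslant V_n$ such that
$$\mu(V_{n+1})\leqslant\inf\{\mu(W): W\leqslant V_n\}+2^{-n},$$
and let $V$ be a lower bound of this sequence. Then $\mu(W)=\mu(V)$ for all $W\leqslant V$.

For any $W\leqslant V$, the function $S1_W$ is constantly equal to $\mu(V)$ on $h_z(W)$. Otherwise Lemma \ref{poset}$(ii)$ would give $W'\leqslant W$ with $S1_W<\mu(V)$ on $h_z(W')$, and hence $\mu(W')<\mu(V)$. Applying this observation to both $V$ and $W$ and subtracting, we obtain
\begin{equation}\label{concentrate}
S1_{V\setminus W}=0\ \text{ on } h_z(W)\qquad\text{for all } W\leqslant V.
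\end{equation}

We claim that
\begin{equation}\label{offdiagonal}
S1_b=0\ \text{ on } h_z(V\setminus b)\qquad\text{for all } b\in\bA \text{ with } b\leqslant V.
\end{equation}
If this fails for $b$, there is $W\leqslant V$ such that $h_z(W\wedge b)=0$ and $S1_b>0$ throughout $h_z(W)$. The set $A=\supp(W\wedge b)$ is not in $\cU_z$, so $h_z(W\wedge e_A)=0$. By Lemma \ref{local}, there is $W'\leqslant W$ with $S1_{W'\wedge e_A}=0$. Since
$$b\leqslant(V\setminus W')\vee(W'\wedge e_A),$$
we deduce from \eqref{concentrate} that $S1_b=0$ on the non-empty set $h_z(W')\subset h_z(W)$. This contradiction proves \eqref{offdiagonal}.

Use Lemma \ref{local} once more, with $A=\nn$, to find $W_0\leqslant V$ such that $S1_{W_0}$ vanishes outside $h_z(V)$. By Lemma \ref{poset}$(ii)$, choose $W_0\geqslant W_1\geqslant\cdots$ such that $T1_V$ has oscillation less than $1/n$ on $h_z(W_n)$ for $n\geqslant1$. Let $W$ be a lower bound of this sequence. Then $T1_V$ has a constant value $c$ on $h_z(W)$.

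Fix $b\in\bA$ with $b\leqslant W$. Outside $h_z(V)$ we have $|T1_b|\leqslant S1_{W_0}=0$. On $h_z(V\setminus b)$ we have $T1_b=0$ by \eqref{offdiagonal}. On $h_z(b)$ we have $T1_{V\setminus b}=0$, by \eqref{offdiagonal} applied to $V\setminus b$, and so $T1_b=T1_V=c$ there. Hence $T1_b=c1_{h_z(b)}=cH_z1_b$. The theorem follows by linearity and continuity.
\end{proof}

\begin{corollary}\label{upper}
Let $j,k,n\geqslant0$ be integers.
\begin{enumerate}[(i)]
\item $m(Y_{j,k})\leqslant k$.
\item For $y\in\nn$, no operator from $C(L_y)^{n+1}$ to $C(L)^n$ is one-to-one.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose $T_1,\ldots,T_d:C(\bA)\to C(L)^n$ are operators. Let $T_i^{l,z}:C(\bA)\to C(L_z)$ be the $l$-th coordinate of $T_i$ followed by restriction to $L_z$. There are countably many of these operators, and the conclusion of Theorem \ref{rigidity} persists when $W$ is decreased. Applying the theorem to them one after another and using Lemma \ref{poset}$(i)$, we obtain a single $W\in\cP$ and $n\times d$ matrices $c_z$ such that
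\begin{equation}\label{matrices}
T_i^{l,z}M_W=c_z(l,i)H_zM_W\qquad\text{for all } i,l,z.
\end{equation}
Since $h_z(W)\neq0$, we have $|c_z(l,i)|\leqslant\|T_i\|$.

$(i)$ Let $n=j+k$ and $d=k+1$, and suppose that $T_1,\ldots,T_d$ take values in $Y_{j,k}\subset C(L)^n$. We show that they fail \eqref{index}. Fix $0<\ee<1/d$. The matrices $c_z$ form a bounded set, so Lemma \ref{irresolvable} gives a non-empty $A\in\bE$ on which every function $z\mapsto c_z(l,i)$ has oscillation at most $\ee$. Put $b=W\wedge e_A$. By \eqref{cut}, $h_z(b)\neq0$ exactly when $z\in A$.

Fix $l\leqslant j$ and $i\leqslant d$, and let $f\in C_F(L)$ be the $l$-th coordinate of $T_i1_b$. By \eqref{matrices},
$$|f|\geqslant\Bigl(\inf_{z\in A}|c_z(l,i)|\Bigr)1_{h(b)}$$
on every $L_z$, and therefore on $L$, in which $\bigcup_zL_z$ is dense. But $h(b)$ meets $F$ by Lemma \ref{F}, so the infimum is $0$. Consequently $|c_z(l,i)|\leqslant\ee$ for all $z\in A$, $l\leqslant j$, and $i\leqslant d$.

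Fix $z_0\in A$. Since $d>k$, there are scalars $s_1,\ldots,s_d$ with $\max_i|s_i|=1$ which solve the $k$ equations
$$\sum_{i=1}^d s_ic_{z_0}(l,i)=0,\qquad j<l\leqslant j+k.$$
It follows that $|\sum_is_ic_z(l,i)|\leqslant d\ee$ for all $z\in A$ and all $l\leqslant n$. By \eqref{matrices},
$$\Bigl\|\sum_{i=1}^ds_iT_iM_b\Bigr\|\leqslant d\ee<1,$$
although $h(b)\neq0$.

$(ii)$ Let $J_1,\ldots,J_{n+1}:C(L_y)\to C(L)^n$ be the restrictions of the given operator to the summands, and apply \eqref{matrices} to $T_i=J_iH_y$. If $z\neq y$, choose $A\in\cU_z\setminus\cU_y$. Then $T_i1_{W\wedge e_A}=0$ while $H_z1_{W\wedge e_A}\neq0$, so $c_z=0$. The $n\times(n+1)$ matrix $c_y$ annihilates some non-zero vector $(s_i)$. Hence $\sum_iJ_i(s_i1_{h_y(W)})=\sum_is_iT_i1_W=0$, and the operator has a non-trivial kernel.
\end{proof}

\section{The lower estimates}

Let $Z=\bigl(\bigoplus_zC(L_z)\bigr)_{c_0}\subset C(L)$. Since $F$ is disjoint from every $L_z$, we have $Z\subset C_F(L)$. The second part of the next lemma is akin to Rosenthal's theorem \cite{Rosenthal} that an injective space containing $c_0(\Gamma)$ contains $\ell_\infty(\Gamma)$. It uses the order structure of a $1$-injective space, however, and does not hold for all injective spaces.

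\begin{lemma}\label{lower}
\begin{enumerate}[(i)]
\item $m(Y_{j,k})\geqslant k$ for all $j,k\geqslant0$.
\item If $Y$ is isomorphic to a $1$-injective space and contains an isomorphic copy of $Z^n$, then $m(Y)\geqslant n$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $T_i$ be $H$, regarded as a map into the $i$-th copy of $C(L)$. Evaluating at $1_b$ verifies \eqref{index}.

$(ii)$ We may assume that $Y=C(\Omega)$ with $\Omega$ Stonean. Fix an operator $U:Z^n\to C(\Omega)$ with $\|Ux\|\geqslant\|x\|$ for all $x$. Let $I_{z,i}$ be the inclusion of $C(L_z)$ into the $i$-th copy of $Z$, and set
$$R_{z,i}=UI_{z,i}H_z:C(\bA)\to C(\Omega).$$
We work in the vector lattice of Proposition \ref{facts}$(vi)$. Suppose $y\neq z$, and choose $A\in\cU_z\setminus\cU_y$. For any $i$ and $l$, we have $R_{y,l}M_{e_A}=0$ and $R_{z,i}M_{e_{\nn\setminus A}}=0$. Hence
$$(|R_{y,l}|\wedge|R_{z,i}|)1\leqslant|R_{y,l}|1_{e_A}+|R_{z,i}|1_{e_{\nn\setminus A}}=0,$$
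so $R_{y,l}$ and $R_{z,i}$ are disjoint. Thus the bands $\mathcal{B}_z$ generated by $\{R_{z,1},\ldots,R_{z,n}\}$ are pairwise disjoint. In particular, for every $N$ and $i$,
$$\Bigl\|\sum_{z\leqslant N}|R_{z,i}|\Bigr\|=\Bigl\|\,\Bigl|\sum_{z\leqslant N}R_{z,i}\Bigr|\,\Bigr\|=\Bigl\|U\sum_{z\leqslant N}I_{z,i}H_z\Bigr\|\leqslant\|U\|.$$
We may therefore define operators $T_i:C(\bA)\to C(\Omega)$ by
$$T_i=\sup_N\sum_{z\leqslant N}R_{z,i}^+-\sup_N\sum_{z\leqslant N}R_{z,i}^-.$$
Band projections preserve suprema, so the component of $T_i$ in $\mathcal{B}_z$ is $R_{z,i}$. Consequently $|\sum_is_iT_i|\geqslant|\sum_is_iR_{z,i}|$ for all scalars $s_i$ and all $z$. If $h(b)\neq0$, choose $z$ with $h_z(b)\neq0$. By Proposition \ref{facts}$(vi)$,
$$\Bigl\|\sum_is_iT_iM_b\Bigr\|\geqslant\Bigl\|\sum_is_iR_{z,i}M_b\Bigr\|\geqslant\Bigl\|U\sum_is_iI_{z,i}1_{h_z(b)}\Bigr\|\geqslant\max_i|s_i|.$$
This is \eqref{index}.
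\end{proof}

\begin{corollary}
For all $j,k\geqslant0$, $m(Y_{j,k})=k$. Moreover, Theorems \ref{main theorem} and \ref{classification} hold.
\end{corollary}

\begin{proof}
The value of the index is given by Corollary \ref{upper}$(i)$ and Lemma \ref{lower}$(i)$.

Let $\Pi:C(L)\to C(L)$ be composition with a retraction of $L$ onto $F$. It is a norm one projection with kernel $C_F(L)$. Thus $Y_{j,k}$ is the range of a projection of norm at most $2$ on the $1$-injective space $C(L)^{j+k}$, and so is $2$-injective. It is $1$-injective when $j=0$. Conversely, suppose $Y_{j,k}$ is isomorphic to a $1$-injective space. Since it contains $Z^{j+k}$, Lemma \ref{lower}$(ii)$ gives $k=m(Y_{j,k})\geqslant j+k$, so $j=0$. This proves Theorem \ref{classification}$(i)$.

If $k\leqslant k'$ and $j+k\leqslant j'+k'$, then $Y_{j,k}$ embeds into $Y_{j',k'}$ because $C_F(L)\subset C(L)$. Conversely, suppose there is such an embedding. Comparing indices gives $k\leqslant k'$. For any $y\in\nn$, the space $C(L_y)^{j+k}\subset Y_{j,k}$ then embeds into $C(L)^{j'+k'}$, so $j+k\leqslant j'+k'$ by Corollary \ref{upper}$(ii)$. This proves Theorem \ref{classification}$(ii)$.

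Let $K$ be the quotient of $L\times\{0,1\}$ obtained by identifying $(x,0)$ with $(x,1)$ for each $x\in F$. This equivalence relation is closed, so $K$ is compact and Hausdorff. Isometrically,
$$C(K)=\{(f,g)\in C(L)^2: f|_F=g|_F\}.$$
The formula
$$(f,g)\mapsto\Bigl(f-\tfrac12\Pi(f-g),\ g+\tfrac12\Pi(f-g)\Bigr)$$
defines a projection of $C(L)^2$ onto $C(K)$ of norm at most $2$, so $C(K)$ is $2$-injective. The map $(f,g)\mapsto(f-g,g)$ is an isomorphism of $C(K)$ onto $Y_{1,1}$. Hence $C(K)$ is not isomorphic to a $1$-injective space, which is Theorem \ref{main theorem} for real scalars.

For complex scalars, the same projection shows that $C(K,\mathbb{C})$ is $2$-injective. Suppose it were isomorphic to $C(\Omega,\mathbb{C})$ for a Stonean $\Omega$. Passing to the underlying real spaces, $Y_{2,2}$ would be isomorphic to the real $1$-injective space $C(\Omega)^2$, contrary to Theorem \ref{classification}$(i)$.
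\end{proof}

Two related questions are not settled by these results. One is whether every injective space is isomorphic to $C(K)$ for some compact $K$, not necessarily Stonean. The other is whether the Banach--Mazur distance from an $n$-dimensional $\lambda$-injective space to $\ell_\infty^n$ is bounded by a function of $\lambda$ alone.

\end{document}
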